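\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title[Soliton resolution near multi-solitons]{Soliton resolution near multi-solitons for the cubic Schr\"odinger equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation in $H^1(\R^3)$ near a sum of $K$ ground state solitons which move apart with distinct velocities, possibly accompanied by a large free wave. Under the usual spectral hypothesis for a single soliton, we show that every such solution which obeys a prescribed $H^1$ bound resolves into a subfamily of the solitons and a free wave. All $2^K$ subfamilies occur, and the solutions which keep every soliton form a Lipschitz manifold of codimension $K$. No symmetry, spatial decay or large relative speed is required. The main point is that a soliton can only be lost by following a threshold solution.
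\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^2u=0,\qquad (x,t)\in\R^3\times\R .
\end{equation}
The Cauchy problem is locally well-posed in $H^1(\R^3)$, and a solution can be continued for as long as its $H^1$ norm stays bounded \cite{Caz}. The \emph{mass} and the \emph{energy}
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4
\]
are conserved. Let $Q$ be the \emph{ground state}, that is, the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. For $p=(\theta,y,v,\omega)\in\R/2\pi\mathbb Z\times\R^3\times\R^3\times(0,\infty)$, set
\[
T_ph(x)=\sqrt\omega\,e^{i(\theta+v\cdot(x-y))}\,h\big(\sqrt\omega\,(x-y)\big).
\]
If $v,\omega$ are constant, $\dot y=2v$ and $\dot\theta=\omega+|v|^2$, then $T_{p(t)}Q$ solves \eqref{nls}. We call it a \emph{soliton}.

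\begin{de}
A solution $u$ \emph{resolves into the solitons $j\in J$} if it is global forward in time and there are $u_+\in H^1$ and $C^1$ paths $p_j(t)$, $j\in J$, such that, as $t\to+\infty$,
\[
\Big\|u(t)-\sum_{j\in J}T_{p_j(t)}Q-e^{it\Delta}u_+\Big\|_{H^1}\to0,
\]
$(v_j,\omega_j)\to(v_j^\infty,\omega_j^\infty)$ with $\omega_j^\infty>0$, $\dot y_j\to2v_j^\infty$ and $\dot\theta_j\to\omega_j^\infty+|v_j^\infty|^2$. We call $(v_j^\infty,\omega_j^\infty)$ the \emph{asymptotic parameters}. When $J=\emptyset$, the solution \emph{scatters}.
\end{de}

The dynamics is well understood when there is at most one soliton. Below the threshold $M(Q)E(Q)$, solutions with small gradient scatter \cite{DHR}. At the threshold, Duyckaerts and Roudenko \cite{DR} found two special solutions $Q^\pm$ which approach $e^{it}Q$ exponentially, and proved that there are no others up to symmetries. Campos and Pastor \cite{CP} extended this theory to cubic systems, where the ground state need not be unique. Schlag \cite{Sch} and Beceanu \cite{Be} constructed the center-stable manifold of one soliton. Nakanishi and Schlag \cite{NS} classified the radial solutions slightly above the threshold.

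Much less is known for several solitons. C\^ote, Martel and Merle \cite{CMM} constructed solutions with $K$ solitons and $u_+=0$; see also \cite{Com}. Perelman \cite{Pe} and Rodnianski, Schlag and Soffer \cite{RSS2} proved asymptotic stability of sums of stable solitons, for other nonlinearities and for perturbations with spatial decay. Chen and Moutinho \cite{CM} proved asymptotic stability on a manifold of finite codimension for one-dimensional supercritical equations. The closest result is that of Chen and Jendrej \cite{CJ}, who built the center-stable manifold of multi-solitons in the energy space for the cubic Klein--Gordon equation. These works treat solutions which stay near the multi-soliton. The solutions which leave were studied by Ishizuka and Nakanishi \cite{IN}, for two solitons of a damped Klein--Gordon equation.

To our knowledge, two questions were open for \eqref{nls} when $K\ge2$: whether multi-solitons are conditionally asymptotically stable in the energy space, and what becomes of the nearby solutions which do not stay close to them. We answer the first, and we answer the second for bounded solutions.

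We use one piece of spectral information. It concerns a single soliton, and is the input on which \cite{Sch,Be,NS} also rest. Let $\cL$ be the linearization of \eqref{nls} at $e^{it}Q$ (Section \ref{S3}). Its real eigenvalues are $0$ and $\pm e_0$.
\begin{itemize}
\item[(H)] \emph{The complexification of $\cL$ has no other eigenvalues, and the endpoints $\pm i$ of its essential spectrum are not resonances.}
\end{itemize}
The gap property which underlies (H) was checked numerically in \cite{DS} and proved for radial functions in \cite{CHS}. Embedded eigenvalues were excluded by a numerically assisted proof in \cite{MS}. We do not reprove these facts, and \emph{we assume \textup{(H)} throughout}.

Fix $K\ge0$, distinct $v_1^*,\dots,v_K^*\in\R^3$, and $\omega_1^*,\dots,\omega_K^*>0$. For $\varphi\in H^1$, put
\[
[\varphi]=\|e^{it\Delta}\varphi\|_{L^2([0,\infty);W^{1,6})}+\|e^{it\Delta}\varphi\|_{L^\infty([0,\infty);L^3\cap L^6)}.
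\]
This quantity is small if $\varphi$ is small in $H^1$. It is also small if $\varphi$ is a late state of any free wave in $H^1$, however large. Let $\cD(\delta)$ be the set of functions $u_0=\sum_{j=1}^KT_{p_j}Q+r_0\in H^1$ such that
\begin{equation}\label{data}
|v_j-v_j^*|+|\omega_j-\omega_j^*|\le\delta,\qquad (y_j-y_k)\cdot(v_j^*-v_k^*)\ge\delta^{-1}\ \ (j\ne k),\qquad [r_0]\le\delta .
\end{equation}
The middle condition says that the solitons are far apart and receding. We say that $u$ is \emph{bounded by $\Lambda$} if $\|u(t)\|_{H^1}\le\Lambda$ on its forward interval of existence.

\begin{teo}[Soliton resolution]\label{T1}
For all $\Lambda,\varepsilon>0$ there is $\delta>0$ with the following property. If $u(0)\in\cD(\delta)$ and $u$ is bounded by $\Lambda$, then there is $J\subset\{1,\dots,K\}$ such that $u$ resolves into the solitons $j\in J$, with asymptotic parameters within $\varepsilon$ of $(v_j^*,\omega_j^*)$.
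\end{teo}

The next result describes a full neighborhood of any solution for which resolution holds.

\begin{teo}[Center-stable manifold]\label{T2}
Let $u$ be a solution on $[0,\infty)$ which resolves into $K$ solitons with distinct $v_j^\infty$. There is a Lipschitz submanifold $\cM\subset H^1$ of codimension $K$, passing through $u(0)$, such that the following holds.
\begin{itemize}
\item[(i)] Every solution with data in $\cM$ resolves into $K$ solitons. Its asymptotic parameters tend to those of $u$ as its data tend to $u(0)$.
\item[(ii)] For every $\Lambda$ there is a neighborhood $\mathcal U$ of $u(0)$ such that every solution with data in $\mathcal U\setminus\cM$ which is bounded by $\Lambda$ resolves into a proper subfamily of the solitons.
\end{itemize}
\end{teo}

Thus resolution into ground states with distinct velocities is an open property among the solutions bounded by $\Lambda$. The theorem applies to the multi-solitons of \cite{CMM}. It also applies to solutions with arbitrarily large radiation, which exist by Lemma \ref{exist} and Corollary \ref{alt}. Finally, no outcome in Theorem \ref{T1} can be excluded.

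\begin{teo}[All subfamilies occur]\label{T3}
There is $\Lambda_0$ such that, for every $J\subset\{1,\dots,K\}$ and every $\delta>0$, some solution with $u(0)\in\cD(\delta)$ and $\|r_0\|_{H^1}\le\delta$ is bounded by $\Lambda_0$ and resolves into exactly the solitons $j\in J$.
\end{teo}

In Theorem \ref{T1}, $\delta$ depends on $\Lambda$. We do not prove that the solutions which exceed $\Lambda$ blow up; see \cite{Y} for recent progress on finite-time blow-up without symmetry.

The main difficulty is that a disintegrating soliton is a large perturbation. It can start to disintegrate at an arbitrarily late time, possibly together with others, and the remaining solitons must then survive in its radiation. We deal with this by the mechanism of \cite{CP,DR}: integrable decay forces the modulation parameters to converge, and exponential convergence to a ground state leaves only three possible orbits. We apply it to each soliton separately, backward from the moment at which the solution is ejected. In the limit $\delta\to0$, each soliton is replaced by a threshold solution. This solution is the soliton itself, or blows up, or scatters. Since it has exactly the mass and energy of the soliton, the conservation laws show that nothing is lost in the limit. The scattered solitons can then be absorbed into $r_0$, and we argue by induction on $K$.

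Sections \ref{S2} and \ref{S3} collect the known tools and prove Strichartz estimates for several modulated solitons. Section \ref{S4} develops the modulation theory. Ejected solutions are studied in Section \ref{S5}, and trapped solutions are constructed in Section \ref{S6}. The main theorems are proved in Section \ref{S7}.

\section{Notation and preliminaries}\label{S2}

We regard $L^2$ as a real Hilbert space, with $\langle g,h\rangle=\operatorname{Re}\int g\bar h$. We write $f(u)=|u|^2u$, $f'(R)h=2|R|^2h+R^2\bar h$ and $W(x)=\langle x\rangle^{-2}$. The operators $P_{\le\lambda}$ and $P_{>\lambda}$ are smooth frequency projections. Implicit constants may depend on $K$, $v_j^*$ and $\omega_j^*$. For an interval $I$, set
\begin{gather*}
\|z\|_{S(I)}=\|z\|_{L^\infty_IH^1}+\|z\|_{L^2_IW^{1,6}},\qquad \|F\|_{S'(I)}=\|F\|_{L^2_IW^{1,6/5}},\\
\|z\|_{Z(I)}=\|z\|_{L^2_IW^{1,6}}+\|z\|_{L^\infty_I(L^3\cap L^6)}\lesssim\|z\|_{S(I)} .
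\end{gather*}
We use the endpoint Strichartz estimate \cite{KT} and the local smoothing estimate,
\begin{gather}
\|z\|_{L^\infty_IL^2\cap L^2_IL^6}\lesssim\|z(0)\|_{L^2}+\|(\partial_t-i\Delta)z\|_{L^2_IL^{6/5}}\qquad(0\in I),\label{str}\\
\|W(\cdot-y)e^{it\Delta}P_{>\lambda}\varphi\|_{L^2(\R\times\R^3)}\lesssim\lambda^{-1/2}\|\varphi\|_{L^2}.\label{kato}
\end{gather}
By \eqref{str}, density and the dispersive estimate,
\begin{equation}\label{bracket}
[\varphi]\lesssim\|\varphi\|_{H^1},\qquad \lim_{T\to+\infty}[e^{iT\Delta}\varphi]=0\quad\text{for all }\varphi\in H^1 .
\end{equation}
H\"older's inequality, with $\frac56=\frac13+\frac13+\frac16$, gives
\begin{equation}\label{prod}
\|z_1z_2z_3\|_{S'}\lesssim\|z_1\|_Z\|z_2\|_Z\|z_3\|_Z,\qquad \|Rz_1z_2\|_{S'}\lesssim\|R\|_{L^\infty_tW^{1,3}}\|z_1\|_Z\|z_2\|_Z .
\end{equation}
Note that the $H^1$ norm does not appear on the right. This is why large radiation is allowed.

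For a $C^1$ path $p(t)$, a direct computation gives
\begin{equation}\label{frame}
(\partial_t-i\Delta)T_ph=T_p\big(\partial_th-i\omega(\Delta-1)h+m\cdot\Gamma h\big),\qquad f(T_ph)=\omega T_pf(h),
\end{equation}
where $\Gamma h=(ih,\ ixh,\ \nabla h,\ h+x\cdot\nabla h)$ and
\[
m=\Big(\dot\theta-v\cdot\dot y+|v|^2-\omega,\ \ \omega^{-1/2}\dot v,\ \ -\omega^{1/2}(\dot y-2v),\ \ \frac{\dot\omega}{2\omega}\Big)\in\R^8 .
\]
Solitons correspond to $m\equiv0$.

We now recall the result on threshold solutions. See \cite[Theorem 2 and Section 7]{DR}, and \cite[Theorem 1.1 and Section 8]{CP} for systems.

\begin{teo}\label{DR}
There are solutions $Q^\pm$ of \eqref{nls} with $\|Q^\pm(t)-e^{it}Q\|_{H^1}\lesssim e^{-e_0t}$ for $t\ge0$, such that $Q^+$ blows up in finite negative time, while $Q^-$ is global and scatters as $t\to-\infty$. If a solution $U$ satisfies $\|U(t)-e^{it}Q\|_{H^1}\lesssim e^{-ct}$ as $t\to+\infty$ for some $c>0$, then $U=e^{it}Q$ or $U=e^{-it_0}Q^\pm(\cdot+t_0)$ for some $t_0\in\R$.
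\end{teo}

Reversing time and applying the symmetries, we obtain the form that we need.

\begin{cor}\label{thr}
Let $R$ be a soliton, and let $U$ be a solution on $\R$ with $\|U(t)-R(t)\|_{H^1}\lesssim e^{ct}$ as $t\to-\infty$, for some $c>0$. Then either $U=R$, or $U$ scatters as $t\to+\infty$. For every $R$ there is such a $U$ which scatters.
\end{cor}

\section{The linearized equation}\label{S3}

\subsection{Properties of the linearized operator}
If $u=e^{it}(Q+h)$, then $\partial_th=\cL h+O(h^2)$, where
\[
\cL h=i\big(\Delta h-h+f'(Q)h\big).
\]
The following facts can be found in \cite{We,Sch}. The generalized kernel $\cN$ of $\cL$ has the eight components of $\Gamma Q$ as a basis, and $\cL^2=0$ on $\cN$. There are Schwartz functions $Y^u,Y^s$ with $\cL Y^u=e_0Y^u$ and $\cL Y^s=-e_0Y^s$. The spectral projection onto $\cN\oplus\R Y^u\oplus\R Y^s$ commutes with $\cL$ and has the form
\[
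P_dh=\Pi h+\alpha^u(h)Y^u+\alpha^s(h)Y^s,\qquad \Pi h\in\cN .
\]
All of its coefficients are inner products with Schwartz functions. Under (H), one has $\|e^{t\cL}(1-P_d)\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$ \cite{Sch,ES}. Since $W\in L^2$, it follows that
\begin{equation}\label{decay}
\|We^{t\cL}(1-P_d)W\|_{L^2\to L^2}\lesssim\langle t\rangle^{-3/2}.
\end{equation}
This is our only use of (H).

Following an idea of Beceanu \cite{Be}, we damp the discrete modes. Set
\[
B=if'(Q)-(\cL+1)P_d,\qquad \mathcal A=i(\Delta-1)+B=\cL(1-P_d)-P_d .
\]
Then $B=WB_0W$ with $B_0$ bounded on $L^2$, and $e^{t\mathcal A}=e^{t\cL}(1-P_d)+e^{-t}P_d$. Hence
\begin{equation}\label{decayA}
\|We^{t\mathcal A}W\|_{L^2\to L^2}\lesssim\langle t\rangle^{-3/2},\qquad t\ge0 .
\end{equation}

\subsection{Strichartz estimates for several solitons}
Given paths $p_j(t)$, we write $T_j=T_{p_j(t)}$, $R_j=T_jQ$ and $B_j=\omega_jT_jBT_j^{-1}$. Note that
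\begin{equation}\label{Bj}
if'(R_j)z=B_jz+\omega_jT_j(\cL+1)P_dT_j^{-1}z .
\end{equation}
For potentials which move on straight lines, related estimates were proved in \cite{RSS1,DSY}. In the energy space the trajectories need not stay near any line, so we only assume that their velocities are nearly constant.

\begin{prop}\label{lin}
There is $\eta_0>0$ such that the following holds. Let $p_j$ be $C^1$ paths on $I=[0,\tau]$ with
\[
|m_j|+|v_j-v_j^*|+|\omega_j-\omega_j^*|\le\eta_0,\qquad |y_j-y_k|\ge\eta_0^{-1}\quad(j\ne k).
\]
If $z\in C(I;H^1)$ solves $\partial_tz=i\Delta z+\sum_jB_jz+F$, then
\[
\|z\|_{S(I)}\lesssim\|z(0)\|_{H^1}+\|F\|_{S'(I)},
\]
with a constant which does not depend on $\tau$ or on the paths.
\end{prop}

\begin{proof}
We first show that, for solutions $z\in C(I;L^2)$,
\begin{equation}\label{L2}
\|z\|_{L^\infty_IL^2\cap L^2_IL^6}\lesssim\|z(0)\|_{L^2}+\|F\|_{L^2_IL^{6/5}} .
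\end{equation}
Put $g_j=WT_j^{-1}z$, so that $B_jz=\omega_jT_jWB_0g_j$. Since $W\in L^3$, by \eqref{str} it is enough to bound $g=(g_j)$ in $\mathcal H=L^2(I;L^2)^K$ by the right side of \eqref{L2}. Duhamel's formula reads $g=g^0+\cK B_0g$. Here $g^0$ satisfies the required bound, by \eqref{str}, and
\[
(\cK g)_j(t)=\sum_k\int_0^t\cK_{jk}(t,s)g_k(s)\,ds,\qquad \cK_{jk}(t,s)=\omega_k(s)\,WT_j(t)^{-1}e^{i(t-s)\Delta}T_k(s)W .
\]
Let $\cK^0$ be the diagonal operator of the same form with kernels
\[
\cK_j^0(t-s)=\omega_j^*\,We^{i\omega_j^*(t-s)(\Delta-1)}W .
\]

\emph{Step 1: $\|g\|_{\mathcal H}\lesssim\|(1-\cK^0B_0)g\|_{\mathcal H}$.} Let $\tilde g=(1-\cK^0B_0)g$, and let $\zeta_j$ solve
\[
\partial_t\zeta_j=i\omega_j^*(\Delta-1)\zeta_j+\omega_j^*WB_0g_j,\qquad\zeta_j(0)=0 .
\]
Then $g_j=\tilde g_j+W\zeta_j$, and so $\partial_t\zeta_j=\omega_j^*\mathcal A\zeta_j+\omega_j^*WB_0\tilde g_j$. By \eqref{decayA} and Young's inequality, $\|W\zeta_j\|_{L^2_IL^2}\lesssim\|\tilde g_j\|_{L^2_IL^2}$.

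\emph{Step 2: $\|\cK-\cK^0\|_{\mathcal H\to\mathcal H}\to0$ as $\eta_0\to0$, uniformly in $\tau$ and in the paths.} All the kernels have $L^2\to L^2$ norm $O(\langle t-s\rangle^{-3/2})$. Given $L>1$, the regions $t-s>L$ and $t-s<1/L$ therefore contribute $O(L^{-1/2})$. We now fix $L$ and restrict to $1/L\le t-s\le L$.

Suppose $j=k$. Let $\tilde p$ be the value at time $t$ of the path with $m\equiv0$ which equals $p_j(s)$ at time $s$. By \eqref{frame},
\[
T_j(t)^{-1}e^{i(t-s)\Delta}T_j(s)=T_q\,e^{i\omega_j(s)(t-s)(\Delta-1)},\qquad T_q:=T_j(t)^{-1}T_{\tilde p},
\]
and $q=(0,0,0,1)+O_L(\eta_0)$. The operator $WT_qe^{i\sigma(\Delta-1)}W$ has integral kernel $W(x)W(x')$ times a bounded function which is continuous in $(q,\sigma)$, for $\sigma$ in compact subsets of $(0,\infty)$. By dominated convergence, it is continuous in $(q,\sigma)$ for the Hilbert--Schmidt norm. Hence $\cK_{jj}(t,s)-\cK_j^0(t-s)\to0$ uniformly.

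Suppose $j\ne k$. Insert $P_{\le\lambda}+P_{>\lambda}$ next to $e^{i(t-s)\Delta}$. Since $|y_j(t)-y_j(s)|\lesssim L$, estimate \eqref{kato} shows that the high frequencies contribute $O_L(\lambda^{-1/2})\|h\|_{L^2}$ to
\begin{equation}\label{off}
\Big(\int_{I\cap[s,s+L]}\|\cK_{jk}(t,s)h\|_{L^2}^2\,dt\Big)^{1/2}.
\end{equation}
The convolution kernel of $e^{i(t-s)\Delta}P_{\le\lambda}$ lies in a bounded subset of the Schwartz class, depending on $\lambda$ and $L$. Moreover $|y_j(t)-y_k(s)|\ge\eta_0^{-1}-CL$. So, for fixed $\lambda$, the low frequencies contribute $o(1)\|h\|_{L^2}$ as $\eta_0\to0$. It follows that \eqref{off} is $o(1)\|h\|_{L^2}$, uniformly in $s$. By the Cauchy--Schwarz inequality in $s$, the corresponding part of $\cK$ has norm $L^{1/2}o(1)$. Letting $\eta_0\to0$ and then $L\to\infty$ completes Step 2.

The two steps give $\|g\|_{\mathcal H}\lesssim\|g^0\|_{\mathcal H}$, and hence \eqref{L2}. Finally, $\nabla z$ solves the same equation with source $\nabla F+\sum_j[\nabla,B_j]z$. The commutators are uniformly bounded from $L^6$ to $L^{6/5}$. Applying \eqref{L2} to $z$ and then to $\nabla z$ ends the proof.
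\end{proof}

\section{Modulation theory}\label{S4}

\subsection{Modulation with orthogonality}
Fix a small $\eta_1>0$. Let $\cO$ be the set of $\varphi\in H^1$ such that $\|\varphi-\sum_jT_{q_j}Q\|_{L^3}<\eta_1$ for some parameters $q_j$ whose components $(v,\omega)$ are within $\eta_1$ of $(v_j^*,\omega_j^*)$ and whose centers are more than $\eta_1^{-1}$ apart.

\begin{lemma}\label{mod}
Every $\varphi\in\cO$ can be written as
\[
\varphi=\sum_jT_{p_j}Q+r,\qquad \Pi T_{p_j}^{-1}r=0\ \text{ for all }j,\qquad \sum_j|p_j-q_j|\lesssim\Big\|\varphi-\sum_jT_{q_j}Q\Big\|_{L^3}.
\]
The $p_j$ are locally unique, do not depend on the choice of the $q_j$, and are continuous in $\varphi$. They are $C^1$ in time along solutions of \eqref{nls}.
\end{lemma}

\begin{proof}
The $8K$ conditions are pairings with Schwartz functions. Since $\Gamma Q$ is a basis of $\cN$, their Jacobian in $(p_j)$ is close to a uniformly invertible block diagonal matrix. The implicit function theorem applies. Two admissible choices of the $q_j$ are close to each other, because the two sums are close in $L^3$ and the $v_j^*$ tell the solitons apart. Regularity in time follows from $u\in C^1_tH^{-1}$.
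\end{proof}

On $\cO$ we define the \emph{unstable} and \emph{stable coordinates}
\[
a_j=\alpha^u(T_{p_j}^{-1}r),\qquad a_j^s=\alpha^s(T_{p_j}^{-1}r),\qquad a=(a_1,\dots,a_K),
\]
and the separation $d=\min_{j\ne k}|y_j-y_k|$, with $d=\infty$ if $K\le1$. If $\varphi\in\cD(\delta)$, then Lemma \ref{mod} changes the parameters in \eqref{data} by $O(\delta)$. Hence $[r]+|a|+|a^s|\lesssim\delta$.

Let $u$ be a solution with values in $\cO$. By \eqref{frame},
\begin{equation}\label{eqr}
\partial_tr=i\Delta r+\sum_jif'(R_j)r-\sum_jT_j(m_j\cdot\Gamma Q)+iN,
\end{equation}
where $N=f(\sum_jR_j+r)-\sum_jf(R_j)-\sum_jf'(R_j)r$. Each term of $N$ either contains two different solitons or is at least quadratic in $r$.

\begin{lemma}\label{ode}
If $\|r\|_{L^6}$ is small, then
\[
\sum_j\Big(|m_j|+|\dot a_j-e_0\omega_ja_j|+|\dot a_j^s+e_0\omega_ja_j^s|\Big)\lesssim\|r\|_{L^6}^2+d^{-3}.
\]
\end{lemma}

\begin{proof}
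By \eqref{frame} and \eqref{eqr}, the function $h_j=T_j^{-1}r$ satisfies
\[
\partial_th_j=\omega_j\cL h_j-m_j\cdot\Gamma(Q+h_j)+T_j^{-1}\Big(iN+\sum_{k\ne j}\big(if'(R_k)r-T_k(m_k\cdot\Gamma Q)\big)\Big).
\]
Tested against a fixed Schwartz function, $m_j\cdot\Gamma h_j$ is $O(|m_j|\|r\|_{L^6})$, and the last term is $O(\|r\|_{L^6}^2+d^{-3}(1+|m|))$. Since $\Pi h_j=\Pi\cL h_j=0$, applying $\Pi$ gives the bound on $m$. Applying $\alpha^u$ and $\alpha^s$, which vanish on $\cN$, gives the other two bounds.
\end{proof}

\subsection{Trapped and ejected solutions}

\begin{prop}\label{boot}
There is $c_*>0$ such that the following holds if $\eta$ is small and $\delta$ is small depending on $\eta$. Let $u(0)\in\cD(\delta)$. Then $u$ exists and stays in $\cO$ up to the first time $\tau\in(0,\infty]$ at which $|a|=\eta$. Set $\ell(t)=e^{it\Delta}r(0)$ and $z=r-\ell$. For finite $t\le\tau$ and $j\ne k$,
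\begin{gather}
\|z\|_{S([0,t])}+\|(\partial_t-i\Delta)z\|_{S'([0,t])}+\|r\|_{Z([0,t])}\lesssim\delta+|a(t)|,\label{b1}\\
\|m\|_{L^1\cap L^\infty([0,t])}\lesssim\delta^2+|a(t)|^2,\qquad (y_j-y_k)(t)\cdot(v_j^*-v_k^*)\ge\frac1{2\delta}+|v_j^*-v_k^*|^2t,\label{b2}\\
c_*|a|\le\frac{d}{dt}|a|\lesssim|a|\qquad\text{whenever }|a|\ge\delta^{3/2}.\label{b3}
\end{gather}
The implicit constants do not depend on $\eta$ or $\delta$.
\end{prop}

\begin{proof}
Put $X(t)=\|r\|_{Z([0,t])}$, so that $X(0)\lesssim\delta$. Consider an interval $[0,t]$ on which $u\in\cO$, $|a|\le\eta$ and $X\le\eta^{1/2}$, and on which the second inequality in \eqref{b2} holds with half of its right side. Then $d(s)\gtrsim\delta^{-1}+s$, and Lemma \ref{ode} gives
\begin{equation}\label{mm}
\|m\|_{L^1\cap L^\infty([0,t])}\lesssim\big\|\,\|r\|_{L^6}^2+d^{-3}\big\|_{L^1\cap L^\infty([0,t])}\lesssim\delta^2+X(t)^2 .
\end{equation}
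So $(v_j,\omega_j,\dot y_j)$ stays within $O(\eta)$ of $(v_j^*,\omega_j^*,2v_j^*)$. This proves the second inequality in \eqref{b2}, and shows that Proposition \ref{lin} applies.

We integrate the equation for $a^s$ forward from time $0$, and the equation for $a$ backward from time $t$. By Young's inequality,
\[
\|a\|_{L^2([0,t])}+\|a^s\|_{L^2([0,t])}\lesssim\delta+|a(t)|+X(t)^2 .
\]
By \eqref{Bj} and \eqref{eqr}, we have $z(0)=0$ and $\partial_tz=i\Delta z+\sum_jB_jz+F$, where
\[
F=\sum_j\Big(B_j\ell+\omega_jT_j(\cL+1)(a_jY^u+a_j^sY^s)-T_j(m_j\cdot\Gamma Q)\Big)+iN .
\]
Here $\|B_j\ell\|_{S'}\lesssim[r(0)]\lesssim\delta$, and $\|N\|_{S'}\lesssim\delta^2+X(t)^2$ by \eqref{prod}. Proposition \ref{lin} now gives
\[
\|z\|_{S([0,t])}+\|F\|_{S'([0,t])}+X(t)\lesssim\delta+|a(t)|+X(t)^2 .
\]
The last term can be absorbed, so $X(t)\lesssim\delta+|a(t)|\lesssim\eta$. This improves our assumptions, and it keeps $u$ in $\cO$ and bounded in $H^1$. By continuity, \eqref{b1} and \eqref{b2} hold up to time $\tau$.

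Finally, Lemma \ref{ode} and \eqref{b1} give $|\dot a_j-e_0\omega_ja_j|\lesssim\delta^2+|a|^2$, which implies \eqref{b3}.
\end{proof}

We fix a small $\eta$ from now on. We call $u$ \emph{trapped} if $\tau=\infty$, and \emph{ejected} otherwise.

\begin{cor}\label{alt}
Let $u(0)\in\cD(\delta)$ with $\delta$ small.
\begin{itemize}
\item[(i)] If $u$ is trapped, then $\|z\|_{S([0,\infty))}+\|r\|_{Z([0,\infty))}\lesssim\delta$, and $u$ resolves into $K$ solitons whose asymptotic parameters are within $O(\delta)$ of $(v_j^*,\omega_j^*)$.
\item[(ii)] If $u$ is ejected, then $\tau\gtrsim\log(1/\delta)$, and $|a(t)|\le\delta+\eta e^{-c_*(\tau-t)}$ on $[0,\tau]$.
\end{itemize}
\end{cor}

\begin{proof}
Part (ii) follows from \eqref{b3} and $|a(0)|\lesssim\delta$. In case (i), \eqref{b3} forces $|a|<\delta^{3/2}$ for all time, so \eqref{b1} gives the stated bounds. It also gives $(\partial_t-i\Delta)r\in S'([0,\infty))$. By \eqref{str}, $e^{-it\Delta}r(t)$ converges in $H^1$ to some $u_+$. In particular $\|r(t)\|_{L^6}\to0$, and so $m(t)\to0$ by Lemma \ref{ode}. Since $\|m\|_{L^1}\lesssim\delta^2$, the parameters $v_j$ and $\omega_j$ converge as stated.
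\end{proof}

\section{Behavior of ejected solutions}\label{S5}

For $J\subset\{1,\dots,K\}$, let $\cD_J(\delta)$ be defined as in \eqref{data}, using only the solitons $j\in J$. The next result says that a bounded solution which is ejected returns to the same setting, with fewer solitons.

\begin{prop}\label{eject}
Let $u_n$ be ejected solutions, all bounded by $\Lambda$, with $u_n(0)\in\cD(\delta_n)$ and $\delta_n\to0$. Along a subsequence, there are a proper subset $J\subset\{1,\dots,K\}$, times $s_n>0$ and numbers $\delta_n'\to0$ such that $u_n(s_n)\in\cD_J(\delta_n')$.
\end{prop}

\begin{proof}
The $u_n$ are global forward in time, and their ejection times $\tau_n$ tend to infinity. We add an index $n$ to the objects of Proposition \ref{boot}. The free waves $\ell_n$ are bounded in $H^1$, and $\|\ell_n\|_{Z([0,\infty))}\to0$. By \eqref{b1}, \eqref{b2} and Corollary \ref{alt}(ii), for $-\tau_n\le t\le0$,
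\begin{equation}\label{back}
\|z_n(\tau_n+t)\|_{H^1}\lesssim\delta_n+\eta e^{c_*t},\qquad \|m_n\|_{L^1\cap L^\infty([0,\tau_n+t])}\lesssim\delta_n^2+\eta^2e^{2c_*t}.
\end{equation}
Define
\[
G_{j,n}\varphi=e^{i\theta_{j,n}(\tau_n)}\varphi\big(\cdot-y_{j,n}(\tau_n)\big).
\]
By \eqref{b2}, the translations attached to different indices $j$ diverge from one another.

\emph{Step 1: the limit profiles are threshold solutions.} The functions $G_{j,n}^{-1}u_n(\tau_n+\cdot)$ solve \eqref{nls} and are bounded in $L^\infty_tH^1\cap W^{1,\infty}_tH^{-1}$. Along a subsequence,
\begin{equation}\label{weak}
G_{j,n}^{-1}u_n(\tau_n+t)\rightharpoonup U_j(t)\quad\text{in }H^1,\text{ for every }t\in\R .
\end{equation}
By local compactness, $U_j\in L^\infty(\R;H^1)$ solves \eqref{nls}. By uniqueness in this class \cite[Section 4.2]{Caz}, it is a global strong solution.

By the Arzel\`a--Ascoli theorem, we may also assume that the paths
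\[
p_{j,n}(\tau_n+t)-\big(\theta_{j,n}(\tau_n),\,y_{j,n}(\tau_n),\,0,\,0\big)
\]
converge locally uniformly on $(-\infty,0]$ to a path $\bar p_j(t)$. The second bound in \eqref{back} shows that
\[
|\bar v_j-v_j^*|+|\bar\omega_j-\omega_j^*|+|\dot{\bar y}_j-2v_j^*|+\big|\dot{\bar\theta}_j-\omega_j^*-|v_j^*|^2\big|\lesssim\eta^2e^{2c_*t}.
\]
Integrating from $-\infty$, we find a soliton $R_j^*$ with parameters $(v_j^*,\omega_j^*)$ such that
\begin{equation}\label{par}
\|T_{\bar p_j(t)}Q-R_j^*(t)\|_{H^1}\lesssim\eta^2e^{2c_*t},\qquad t\le0 .
\end{equation}
After applying $G_{j,n}^{-1}$, both $\ell_n$ and the other solitons tend weakly to zero. The first bound in \eqref{back} therefore gives $\|U_j(t)-T_{\bar p_j(t)}Q\|_{H^1}\lesssim\eta e^{c_*t}$. Thus $U_j-R_j^*$ decays exponentially in $H^1$ as $t\to-\infty$. In particular,
\begin{equation}\label{ME}
M(U_j)=M(R_j^*),\qquad E(U_j)=E(R_j^*).
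\end{equation}
By Corollary \ref{thr}, either $U_j=R_j^*$ or $U_j$ scatters forward in time. Let $J=\{j:U_j=R_j^*\}$.

The set $J$ is proper. Indeed, $a_{j,n}(\tau_n)\to\alpha^u(T_{\bar p_j(0)}^{-1}U_j(0)-Q)$, and for $j\in J$ this limit is $O(\eta^2)$ by \eqref{par}. Since $|a_n(\tau_n)|=\eta$ and $\eta$ is small, this cannot hold for every $j$.

\emph{Step 2: nothing else is created.} We claim that, for every fixed $t\ge0$,
\begin{equation}\label{strong}
w_n:=u_n(\tau_n+t)-\ell_n(\tau_n+t)-\sum_jG_{j,n}U_j(t)\longrightarrow0\quad\text{in }H^1 .
\end{equation}
Put $\varphi_n=u_n-\ell_n$. We first check that
\begin{equation}\label{orth}
\sup_{0\le s\le\tau_n+t}\Big(|\langle\ell_n(s),\varphi_n(s)\rangle|+|\langle\nabla\ell_n(s),\nabla\varphi_n(s)\rangle|\Big)\to0 .
\end{equation}
For $s\le\tau_n$ we have $\varphi_n=\sum_jR_{j,n}+z_n$. The solitons contribute $O(\|\ell_n(s)\|_{L^6})$. Since $\ell_n$ is a free wave and $z_n(0)=0$, Duhamel's formula bounds the contribution of $z_n$ by
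\[
\|\ell_n\|_{L^2_tW^{1,6}}\,\|(\partial_t-i\Delta)z_n\|_{S'([0,\tau_n])}\lesssim\delta_n .
\]
On $[\tau_n,\tau_n+t]$ we have $(\partial_t-i\Delta)\varphi_n=if(u_n)$, whose $S'$ norm is $O(t^{1/2}\Lambda^3)$. So both inner products vary by $O(\delta_nt^{1/2}\Lambda^3)$ there. This proves \eqref{orth}.

By \eqref{orth} and $\|\ell_n\|_{L^\infty_tL^4}\to0$, we have, uniformly for $s\le\tau_n+t$,
\[
M(\varphi_n(s))=M(u_n)-M(\ell_n)+o(1),\qquad E(\varphi_n(s))=E(u_n)-\tfrac12\|\nabla\ell_n\|_{L^2}^2+o(1).
\]
The main terms on the right do not depend on $s$. At $s=0$, $\varphi_n$ is a sum of $K$ diverging solitons. Hence, by \eqref{ME},
\begin{equation}\label{sum}
M(\varphi_n(\tau_n+t))\to\sum_jM(U_j),\qquad E(\varphi_n(\tau_n+t))\to\sum_jE(U_j).
\end{equation}
On the other hand, \eqref{weak} gives $G_{j,n}^{-1}w_n\rightharpoonup0$ for each $j$, so that
\[
M(\varphi_n(\tau_n+t))=\sum_jM(U_j)+\|w_n\|_{L^2}^2+o(1).
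\]
Thus $w_n\to0$ in $L^2$, and by interpolation also in $L^4$. Consequently,
\[
E(\varphi_n(\tau_n+t))=\sum_jE(U_j)+\tfrac12\|\nabla w_n\|_{L^2}^2+o(1),
\]
and \eqref{sum} gives \eqref{strong}.

\emph{Step 3: conclusion.} Choose $t_n\to\infty$ so slowly that \eqref{strong} holds with $t=t_n$, and let $s_n=\tau_n+t_n$. Then
\[
u_n(s_n)=\sum_{j\in J}G_{j,n}R_j^*(t_n)+r_n',\qquad r_n'=\ell_n(s_n)+\sum_{j\notin J}G_{j,n}U_j(t_n)+o_{H^1}(1).
\]
We have $[\ell_n(s_n)]\lesssim\delta_n$. For $j\notin J$ the solution $U_j$ scatters, so $[U_j(t_n)]\to0$ by \eqref{bracket}. Hence $[r_n']\to0$. The remaining solitons have the parameters $(v_j^*,\omega_j^*)$ and the centers $y_{j,n}(\tau_n)+2v_j^*t_n+O(1)$. By \eqref{b2}, they satisfy the middle condition in \eqref{data} with a constant tending to infinity.
\end{proof}

\section{Construction of trapped solutions}\label{S6}

\subsection{Existence}
We use a topological argument, as in \cite{CMM}.

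\begin{lemma}\label{exist}
There is $C_1$ such that, if $\delta$ is small and $u_0=\sum_jT_{p_j}Q+r_0$ satisfies \eqref{data}, then for some $b\in\R^K$ with $|b|\le C_1\delta$ the solution with data $u_0+\sum_jb_jT_{p_j}Y^u$ is trapped.
\end{lemma}

\begin{proof}
For $|b|\le C_1\delta$ these data lie in $\cD(C_2\delta)$, where $C_2$ depends on $C_1$. Since $\Pi Y^u=0$, Lemma \ref{mod} moves the parameters by $O(\delta)$, and $a(0)=b+O(\delta)$. For small $\delta$, these two constants do not depend on $C_1$. Fix $C_1$ so that $|a(0)-b|\le C_1\delta/4$.

Suppose that all these solutions are ejected. Let $t_b\ge0$ be the first time at which $|a|\ge C_1\delta/2$. As $C_1\delta/2\ge(C_2\delta)^{3/2}$, estimate \eqref{b3} shows that this level is crossed transversally. So $t_b$ is continuous in $b$, and $b\mapsto a(t_b)/|a(t_b)|$ is a continuous map from the closed ball to the unit sphere. On the boundary $t_b=0$, and the map is homotopic to $b\mapsto b/|b|$. This contradicts Brouwer's theorem.
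\end{proof}

\subsection{Uniqueness}
Two trapped solutions may drift apart. We therefore compare them only while they are close, using an invariant cone.

\begin{lemma}\label{unique}
Let $\delta$ be small, and let $u,u'$ be trapped solutions with data in $\cD(\delta)$ and $\|u'(0)-u(0)\|_{H^1}\le\delta$. Let $p_j^0$ be parameters for which $u(0)$ satisfies \eqref{data}, and suppose that
\[
u'(0)-u(0)=\zeta+\sum_jb_jT_{p_j^0}Y^u,\qquad \alpha^u(T_{p_j^0}^{-1}\zeta)=0\ \text{ for all }j .
\]
Then $|b|\le\|\zeta\|_{H^1}$.
\end{lemma}

\begin{proof}
Suppose that $|b|>\|\zeta\|_{H^1}$. Let $T_j,R_j,r$ refer to the decomposition of $u$. Put $w=u'-u$, $g_j=T_j^{-1}w$ and $\beta_j=\alpha^u(g_j)$, and let $\gamma_j=P_dg_j-\beta_jY^u$. Let $n(t)=\sup_{s\le t}\|w(s)\|_{H^1}$. Then $\beta(0)=b+O(\delta|b|)$, so $0<n(0)\le A_0|\beta(0)|$ with a fixed $A_0$.

We have
\[
\partial_tw=i\Delta w+\sum_jif'(R_j)w+iG,\qquad G=f(u+w)-f(u)-\sum_jf'(R_j)w .
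\]
Each term of $G$ contains $w$, together with a second factor $w$, or a factor $r$, or two different solitons. Suppose that $n(t)\le\kappa$, where $\kappa$ is small. By \eqref{prod} and Corollary \ref{alt}(i), $\|G\|_{S'([0,t])}\lesssim(\delta+\kappa)\|w\|_{S([0,t])}$. Proposition \ref{lin} and \eqref{Bj} then give
\begin{equation}\label{u1}
n(t)\lesssim n(0)+\|\beta\|_{L^2([0,t])}+\|\gamma\|_{L^2([0,t])}.
\end{equation}
As in the proof of Lemma \ref{ode},
\begin{equation}\label{u2}
|\dot\beta_j-e_0\omega_j\beta_j|+|\dot\gamma_j-\omega_j\cL\gamma_j|\lesssim(\delta+\kappa)\,n .
\end{equation}

Let $A\ge2A_0$, and let $[0,t_1)$ be the largest interval on which $n<A|\beta|$ and $n<\kappa$. If $A(\delta+\kappa)$ is small, then \eqref{u2} gives $\frac d{dt}|\beta|\ge c|\beta|$ there, with a fixed $c>0$. On $\cN\oplus\R Y^s$, the group $e^{t\cL}$ grows at most linearly for $t\ge0$. Therefore
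\[
|\gamma(t)|\lesssim(1+t)|\beta(0)|+\int_0^t(1+t-s)|\beta(s)|\,ds\lesssim|\beta(t)| .
\]
By \eqref{u1}, $n(t)\le C_0|\beta(t)|$ with $C_0$ independent of $A,\kappa,\delta$. We fix $A=2\max(A_0,C_0)$. Since $|\beta|$ grows exponentially and $|\beta|\lesssim n$, we must have $t_1<\infty$ and $n(t_1)=\kappa$. Hence
\begin{equation}\label{u3}
|\beta(t_1)|\ge\kappa/A .
\end{equation}

On the other hand, $\|r+w\|_{L^3}\lesssim\delta+\kappa$ at time $t_1$. By Lemma \ref{mod}, the parameters $p_j'$ of $u'(t_1)$ are within $O(\delta+\kappa)$ of the $p_j$. Write
\[
w=\sum_j(T_{p_j'}Q-T_{p_j}Q)+r'-r .
\]
Both solutions are trapped, so $\|r\|_{L^6}+\|r'\|_{L^6}\lesssim\delta$. Moreover $T_{p_j}^{-1}T_{p_j'}Q-Q$ is an element of $\cN$ up to an error $O(|p_j'-p_j|^2)$, and $\alpha^u$ vanishes on $\cN$. Thus $|\beta(t_1)|\lesssim\delta+\kappa^2$. Choosing first $\kappa$ and then $\delta$ small, we contradict \eqref{u3}.
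\end{proof}

\section{Proofs of the main theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{T1}]
We argue by induction on $K$. If $K=0$, every solution with data in $\cD(\delta)$ is trapped, and Corollary \ref{alt}(i) applies. Let $K\ge1$, and suppose that the statement fails for some $\Lambda$ and $\varepsilon$. Then there are counterexamples $u_n$ with $u_n(0)\in\cD(\delta_n)$ and $\delta_n\to0$. By Corollary \ref{alt}(i), they are ejected for large $n$. Proposition \ref{eject} gives, along a subsequence, $u_n(s_n)\in\cD_J(\delta_n')$ with $|J|<K$ and $\delta_n'\to0$. The induction hypothesis applies to $u_n(s_n+\cdot)$ for large $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $(v_j^*,\omega_j^*)$ to be the asymptotic parameters of $u$. By \eqref{bracket} and $y_j(t)/t\to2v_j^*$, for every $\delta>0$ we have $u(t)\in\cD(\delta)$ for all large $t$. Fix a small $\delta$, and $T$ such that this holds for $t\ge T$. Then $|a(t)|\lesssim\delta$ for $t\ge T$, so $u(T+\cdot)$ is trapped.

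Let $p_j$ be parameters for which $u(T)$ satisfies \eqref{data}. The closed subspace
\[
\mathcal Z=\{\zeta\in H^1:\ \alpha^u(T_{p_j}^{-1}\zeta)=0\text{ for all }j\}
\]
has the span of the $K$ functions $T_{p_j}Y^u$ as a complement. We apply Lemmas \ref{exist} and \ref{unique} with a constant multiple of $\delta$. They show that, for $\zeta\in\mathcal Z$ with $\|\zeta\|_{H^1}<\delta$, there is exactly one $b(\zeta)=O(\delta)$ such that
\[
u(T)+\zeta+\sum_jb_j(\zeta)T_{p_j}Y^u
\]
generates a trapped solution. They also show that $b$ is $1$-Lipschitz and that $b(0)=0$. The flow of \eqref{nls} from time $0$ to time $T$ is a bi-Lipschitz map between neighborhoods of $u(0)$ and $u(T)$. Let $\cM$ be the preimage of the graph of $b$.

Solutions with data in $\cM$ resolve into $K$ solitons, by Corollary \ref{alt}(i). Now let $u_n$ be any solutions with $u_n(0)\to u(0)$. By continuous dependence, there are $T_n\to\infty$ and $\delta_n\to0$ such that
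\[
\sup_{0\le t\le T_n}\|u_n(t)-u(t)\|_{H^1}\to0,\qquad u_n(T_n)\in\cD(\delta_n).
\]
For large $n$ we have $|a_n|<\eta$ on $[T,T_n]$. Hence $u_n(T_n+\cdot)$ is trapped if and only if $u_n(T+\cdot)$ is trapped, that is, if and only if $u_n(0)\in\cM$.

If $u_n(0)\in\cM$, then Corollary \ref{alt}(i), applied from time $T_n$, shows that the asymptotic parameters converge. This proves (i). If $u_n(0)\notin\cM$ and the $u_n$ are bounded by $\Lambda$, then Proposition \ref{eject} applies from time $T_n$. Together with Theorem \ref{T1} for the set $J$, it shows that a subsequence resolves into proper subfamilies. So no sequence of counterexamples to (ii) exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\varepsilon>0$ be small. Let $R_j^*(t)=T_{p_j^*(t)}Q$ be the soliton with $p_j^*(0)=(0,0,v_j^*,\omega_j^*)$. For $j\in J$, put $U_j=R_j^*$. For $j\notin J$, Corollary \ref{thr} and the symmetries provide a global solution $U_j$ which scatters forward in time and satisfies $\|U_j(0)-R_j^*(0)\|_{H^1}\le\varepsilon$. It is a transform of $Q^-$, so its $H^1$ norm is bounded independently of $\varepsilon$. By \eqref{bracket}, there is $L>0$ such that $[U_j(L)]\le\varepsilon$ for $j\notin J$.

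Let $G_{j,n}$ be the translation by $2nv_j^*$. For large $n$, we have $\sum_jG_{j,n}U_j(L)\in\cD_J(C\varepsilon)$. By Lemma \ref{exist}, applied to the family $J$, there are $b_{j,n}=O(\varepsilon)$ such that the solution $u_n$ with
\[
u_n(L)=\sum_{j=1}^KG_{j,n}U_j(L)+\sum_{j\in J}b_{j,n}G_{j,n}T_{p_j^*(L)}Y^u
\]
is trapped for $t\ge L$. By Corollary \ref{alt}(i), it resolves into exactly the solitons $j\in J$. Its $H^1$ norm on $[L,\infty)$ is bounded independently of $n$ and $\varepsilon$.

Pass to a subsequence along which $b_{j,n}\to b_j$. We claim that $b_j=0$ for $j\in J$. As in Step 1 of Proposition \ref{eject}, a subsequence of $G_{j,n}^{-1}u_n$ converges weakly on $[L,\infty)$ to the solution with data $T_{p_j^*(L)}(Q+b_jY^u)$ at time $L$. By Corollary \ref{alt}(i), this limit stays within $O(\varepsilon)$ in $L^3\cap L^6$ of functions $T_pQ$ with $(v,\omega)=(v_j^*,\omega_j^*)+O(\varepsilon)$. It is therefore trapped, as a solution with one soliton. So is $R_j^*$. Lemma \ref{unique}, with $K=1$ and $\zeta=0$, gives $b_j=0$.

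The sum $\sum_jG_{j,n}U_j$ is bounded in $S([0,L])$, and it solves \eqref{nls} up to an error which tends to zero in $S'([0,L])$. At time $L$ it differs from $u_n$ by $o(1)$ in $H^1$. By the standard stability theory on the fixed interval $[0,L]$, the solution $u_n$ extends back to time $0$, and $u_n-\sum_jG_{j,n}U_j\to0$ in $C([0,L];H^1)$. In particular,
\[
\Big\|u_n(0)-\sum_jG_{j,n}R_j^*(0)\Big\|_{H^1}\le K\varepsilon+o(1).
\]
Taking $\varepsilon$ small in terms of $\delta$, and then $n$ large, completes the proof.
\end{proof}

\end{document}
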